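# Positivity for Coulomb branches and the modular characters of rational Cherednik algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the characters of all simple graded modules over the rational Cherednik algebra of $S_n$ in large characteristic $p$, for every parameter in $\mathbb F_p^\times$. We also prove that the category of modules with zero generalized $p$-character is governed by a Koszul algebra. Both results follow from a positivity theorem for the convolution algebras of line operators in any quiver gauge theory with conical Coulomb branch. This theorem also implies that the tilting generators obtained from quantization on the resolved Coulomb branches have Koszul endomorphism algebras.

## 1. Introduction

### 1.1. Two problems

Let $\mathbb F$ be an algebraically closed field of characteristic $p>n\ge2$. The rational Cherednik algebra $H_c$ is generated by $\mathbb F[x_1,\dots,x_n]$, $\mathbb F[y_1,\dots,y_n]$ and $S_n$. The group permutes the variables, and
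$$[y_i,x_j]=c\,(ij)\quad(i\ne j),\qquad [y_i,x_i]=1-c\sum_{j\ne i}(ij).$$
For a partition $\lambda$ of $n$, the Verma module $\Delta(\lambda)=\mathbb F[x]\otimes S^\lambda$ has a unique simple graded quotient $L(\lambda)$, which is finite dimensional.

The first problem is the analogue of Lusztig's character conjecture: **compute the character of $L(\lambda)$ for $c\in\mathbb F_p^\times$ and large $p$.** The best previous results I know are these.

- The case $c=0$ is elementary, and generic $c$ is treated in [DS].
- Bezrukavnikov, Finkelberg and Ginzburg [BFG] related the modules to coherent sheaves on the Hilbert scheme. Losev [Lo] constructed standardly stratified structures, and Webster [W2, W4] described the module categories by generators and relations.
- Bezrukavnikov and Losev [BL] used a categorical Heisenberg action to reduce the problem, for $c=a/b$ and suitable large $p$, to partitions coprime to $b$.
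- Even for $n=3$, some characters in the tables of Balagović and Barnes [BB] are conjectural.

The second problem concerns the tilting generators on symplectic resolutions that come from quantization in characteristic $p$ [Ka]: **are their endomorphism algebras Koszul?** For Hilbert schemes, this is one of the stated motivations of [BL, Remark 1.5]. Koszulity is also predicted by Hikita's conjectures [Hi].

It is known for Slodowy varieties by Bezrukavnikov and Mirković [BM] (see [Pr] for parabolic versions), and for hypertoric varieties [MW, Hi]. It is clear for Procesi bundles, whose endomorphism algebras are skew group algebras. An argument of Kaledin [BM, §5.5] reduces Koszulity to positivity of the grading. Positivity is the missing ingredient in general.

### 1.2. Positivity and Koszulity

Let $G$ be a connected complex reductive group and $N$ a representation, with multiset of weights $\{\varphi\}$. For a cocharacter $\xi$, put
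$$D(\xi)=\frac12\sum_\varphi|\varphi(\xi)|-\sum_{\alpha>0}|\alpha(\xi)|.$$
We make two assumptions.

- **(H1)** $D(\xi)>0$ for all $\xi\neq0$. This says that the Coulomb branch of [BFN] is conical for its standard grading.
- **(H2)** $[G,G]$ is a product of special linear and symplectic groups, and the generic stabilizer of $G$ on $N$ is trivial.

For quiver gauge theories, with loops and multiple edges allowed, (H1) implies (H2); see Lemma 3.1.

A finite set $\mathcal U$ of Iwahori-stable lattices in $N((z))$ defines a graded convolution algebra $A_{\mathcal U}$, with idempotents $e_U$ for $U\in\mathcal U$. We recall it in §2. Call a graded module $M$ *balanced* if every graded dimension $\dim_v e_UM$ is a Laurent polynomial invariant under $v\mapsto v^{-1}$.

**Theorem A.** *Assume (H1) and (H2). Every graded simple $A_{\mathcal U}$-module has a balanced shift. The projective covers $P_i$ of the balanced simple modules satisfy*
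$$\dim_v\operatorname{Hom}(P_i,P_j)\in\delta_{ij}+v\,\mathbb N[[v]].$$

Suppose the Coulomb branch has a BFN resolution $X$, that is, a resolution defined by a flavor cocharacter. For each generic flavor parameter, Webster constructs from quantization a tilting generator $\mathcal T$ on $X$ with $\operatorname{End}(\mathcal T)=A_{\mathcal U}$ for a suitable $\mathcal U$. See [W2, Theorems A, B] and [W3, Theorems D, E].

**Theorem B.** *Assume (H1) and (H2). For each of these tilting generators, $\operatorname{End}(\mathcal T)$ is graded Morita equivalent to a Koszul algebra.*

This applies to Hilbert schemes of the plane and of resolved type $A$ surface singularities, and to Gieseker moduli spaces of all ranks. It also applies to the minuscule resolutions of affine Grassmannian slices in types $ADE$.

### 1.3. The character formula

A *Farey interval* is a connected component of the complement in $(0,1)$ of the fractions with denominator at most $n$. Fix $s$ in a Farey interval.

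The group $\widehat W=\mathbb Z^n\rtimes S_n$ acts on $\mathbb R^n$. Write $|w|$ for the sum of the coordinates of the translation part of $w$. Consider the hyperplanes
$$\text{matter walls: }\ \eta_i\in\mathbb Z,\quad \eta_i-\eta_j\in s+\mathbb Z\ \ (i\ne j);\qquad\text{root walls: }\ \eta_i-\eta_j\in\mathbb Z\ \ (i<j).$$
For points off the walls, set
$$d(\eta,\eta')=\#\{\text{matter walls separating them}\}-2\,\#\{\text{root walls separating them}\}.$$

Number the boxes of $\lambda$ row by row. Let $\kappa_i$ be the content (column minus row) of box $i$, and put $\kappa(\lambda)=\sum_i\kappa_i$. Let $C_\lambda$ be the set of $\eta$ for which the numbers $\theta_i=\eta_i+s\kappa_i$ are positive and strictly increase along rows and down columns. Let $\eta_\lambda\in C_\lambda$ be the point with $\theta_i=i\varepsilon$, for small $\varepsilon>0$. Define
$$\delta_{\lambda,m}(\eta)=\sum_{\substack{w\in\widehat W,\ |w|=-m\\ w\eta\in C_\lambda}}v^{\,d(\eta_\lambda,\,w\eta)}\qquad(m\in\mathbb Z).$$
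The sum is finite. For fixed $\eta$, it vanishes when $m\gg0$.

**Theorem C.**

1. *For each $\lambda$ there are unique polynomials $Q^m_{\lambda\mu}\in v\mathbb Z[v]$, zero for $m\ll0$, such that all values of*
$$\delta_{\lambda,0}+\sum_{\mu,m}Q^m_{\lambda\mu}\,\delta_{\mu,m}\tag{1}$$
*are invariant under $v\mapsto v^{-1}$. They depend only on the Farey interval containing $s$.*

2. *There is a bound $p_0(n)$ such that for all primes $p>p_0(n)$ and all integers $0<c<p$, with $s=c/p$,*
$$\operatorname{ch}L(\lambda)=\operatorname{ch}\Delta(\lambda)+\sum_{\mu,m}Q^m_{\lambda\mu}(1)\;\mathsf q^{\,pm-c(\kappa(\mu)-\kappa(\lambda))}\operatorname{ch}\Delta(\mu).$$
*Here $\operatorname{ch}$ is the graded $S_n$-character, normalized to start in degree zero. Only exponents in $(0,\,pn(n+1)/2]$ contribute.*

3. *For these $p$ and $c$, consider the finite dimensional $H_c$-modules whose composition factors are among the $L(\lambda)$. Their category is equivalent to the category of finite dimensional nilpotent modules over a Koszul algebra.*

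The polynomials are computed by a Kazhdan–Lusztig type recursion, given in §7.4. For example, take $n=2$, $s<1/2$ and $\lambda=(2)$. Then (1) is
$$\delta_{(2),0}-v\,\delta_{(2),1}-v\,\delta_{(1,1),1}+v^2\delta_{(1,1),2}.$$
This gives the familiar Hilbert series $(1-\mathsf q^p)(1-\mathsf q^{p+2c})/(1-\mathsf q)^2$.

The bound $p_0(n)$ is uniform in $c$, and there is no congruence condition on $p$. We do not make the bound explicit.

### 1.4. The idea of the proof

Informally, $A_{\mathcal U}$ is an Ext algebra of pushforward sheaves on $N((z))/G((z))$. The decomposition theorem does not apply to this space. We construct finite dimensional models in which the singular points of a loop can move away from $z=0$, in the spirit of Drinfeld's models for arc spaces [Dr].

The moving points introduce extra correspondences. The key observation is that (H1) makes their contribution semismall, much as for Laumon's resolution [Ku]. They therefore introduce no grading shifts. A weight argument handles the locus where all the points lie at zero.

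## 2. The convolution algebras

In §§2–6, sheaves and homology have complex coefficients.

Put $O=\mathbb C[[z]]$ and $K=\mathbb C((z))$. Fix a maximal torus $T$ and an Iwahori subgroup $I\subset G(O)$ containing it. A *lattice* means an $I$-stable $O$-lattice in $N(K)$. For lattices $U,V$, set
$$\mathfrak X_U=[U/I],\qquad \mathfrak R_{UV}=\big[\{(u,gI)\in U\times G(K)/I: g^{-1}u\in V\}\big/I\big].$$
The stack $\mathfrak R_{UV}$ maps to both $\mathfrak X_U$ and $\mathfrak X_V$. Following [BFN] and [W1, §3], put
$$A_{UV}=H^{BM}_*(\mathfrak R_{UV}),\qquad A_{\mathcal U}=\bigoplus_{U,V\in\mathcal U}A_{UV}.$$

We recall how this is interpreted. Over a closed finite union of Schubert cells, $\mathfrak R_{UV}\to\mathfrak X_U$ is projective. It is pulled back from a *jet stack* $[(U/z^MU)/\bar I]$, where $\bar I$ is the quotient of $I$ by a sufficiently deep congruence subgroup. Homology is computed at such a finite level, and different levels are identified by smooth pullback. One then takes the direct limit over the unions of cells.

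Multiplication is refined intersection over $\mathfrak X_V$, followed by proper pushforward along
$$\mathfrak R_{UV}\times_{\mathfrak X_V}\mathfrak R_{VW}\to\mathfrak R_{UW}.$$

Over the Schubert cell $w$, the space defining $\mathfrak R_{UV}$ is a vector bundle with fiber $U\cap wV$. Hence $A_{UV}$ is free over $H_T^*(\mathrm{pt})$, with one generator for each $w$. We use the symmetric grading, in which this generator has degree
$$d_{UV}(w)=\dim\frac U{U\cap wV}+\dim\frac{wV}{U\cap wV}-2\ell(w).\tag{2}$$
If $w$ has translation part $\xi$, then $d_{UV}(w)-2D(\xi)$ is bounded. By (H1), the algebra $A=A_{\mathcal U}$ is therefore bounded below and has finite dimensional graded pieces.

We use the standard facts about such algebras. Up to shift, the graded simple modules are the heads of the modules $Ae$, for primitive idempotents $e\in A_0$. They are finite dimensional. The idempotent $e$ has rank one on the corresponding simple module and kills the others.

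Call the conclusion of Theorem A *positivity*. It can be stated in the graded idempotent completion of the category of lattices, with morphism spaces $A_{UV}$. It then says that every $U$ is a sum of shifted objects $P_i$, with multiplicities invariant under $v\mapsto v^{-1}$, and that the $P_i$ have the stated Hom spaces. The invariance determines the normalization of each $P_i$, independently of $\mathcal U$.

## 3. Reduction to the case $\det N=1$

**Lemma 3.1.** *Assume (H1).*

1. *If $\det N=1$, a general point of $N$ has closed orbit and finite stabilizer.*
2. *In general, the generic stabilizer is finite. For a quiver gauge theory it is trivial.*

*Proof.* For a cocharacter $\xi\ne0$ of $T$, filter $N$ and $\mathfrak g$ by $\xi$-weights. Suppose $G\cdot N^{\ge0}$ is dense. By generic smoothness, some $u\in N^{\ge0}$ satisfies $\mathfrak gu+N^{\ge0}=N$. The action on $u$ then gives surjections
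$$\mathfrak g/\mathfrak g^{\ge-a}\to N/N^{\ge-a}\qquad(a=0,1,2,\dots).$$
Summing dimensions over $a$ gives
$$\sum_{\alpha>0}|\alpha(\xi)|\ \ge\ \sum_\varphi\max(0,-\varphi(\xi)).$$
Equivalently, $\langle\det N,\xi\rangle\ge2D(\xi)$, and the right side is positive.

There are only finitely many subspaces $N^{\ge0}$. So for general $u$, every nontrivial one-parameter subgroup $\xi$ of $G$ for which $\lim_{t\to0}\xi(t)u$ exists satisfies $\langle\det N,\xi\rangle>0$. The Hilbert–Mumford criterion gives (1).

Apply (1) to the identity component of $\ker(\det N)$. It follows that the identity component of the generic stabilizer in $G$ is a torus of dimension at most one. It is trivial, because $\xi$ and $-\xi$ cannot both pair positively with $\det N$. For a quiver, each stabilizer is an open subset of an affine space of endomorphisms, so it is connected. ∎

**Lemma 3.2.** *It suffices to prove Theorem A when $\det N=1$.*

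*Proof.* Suppose $\det N$ is a nonzero multiple of a primitive character $\chi$. Then $G'=\ker\chi$ is connected, and $(G',N)$ satisfies (H1) and (H2).

Choose a representative $\varpi$ of a length zero element of the extended affine Weyl group with $\operatorname{val}\chi(\varpi)=1$. Let $A^0_{UV}$ be the part of $A_{UV}$ on which $\operatorname{val}\chi(g)=0$. Writing $g=g'\varpi^j$ gives
$$A_{UV}=\bigoplus_{j\in\mathbb Z}A^0_{U,\varpi^jV}.\tag{3}$$
Thus $A$ is the orbit category of $A^0$ under $\varpi$.

The class $c_1(\chi)$ is a central nonzerodivisor of degree two. The quotient of $A^0$ by this class is the convolution category for $G'$, since it is obtained by restricting equivariance to $I\cap G'(K)$. Passing from this quotient to $A^0$ preserves graded simple modules and multiplies graded Hom dimensions by $(1-v^2)^{-1}$. So positivity for $G'$ implies positivity for $A^0$.

The autoequivalence $\varpi$ permutes the normalized objects $P_i$. It does so freely: otherwise (3) would be infinite dimensional in some degree. Choosing one $P_i$ from each orbit proves positivity for $A$. ∎

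**Until the end of §5, assume $\det N=1$.**

By Lemma 3.1 and (H2), there is a nonzero invariant polynomial $f$ such that $G$ acts freely on $N_f=\{f\ne0\}$. By Luna's slice theorem, $N_f\to N_f/\!/G$ is a principal bundle. The group $G$ is special in Serre's sense, so this bundle is Zariski locally trivial. After shrinking $N_f$, we obtain a morphism
$$\gamma:N_f\to G,\qquad\gamma(gu)=g\gamma(u).$$

Fix $\mathcal U$ and write $A=A_{\mathcal U}$. Choose $b'\ge0$ with $U\subset z^{-b'}N(O)$ for all $U\in\mathcal U$, and put $b=b'\deg f$. Define
$$\nu(u)=\operatorname{val}(z^bf(u))\ge0.$$
Since $f$ is invariant, the two pullbacks of $\nu$ to $\mathfrak R_{UV}$ agree.

## 4. Finite dimensional models

### 4.1. Construction

Let $S$ be a $\mathbb C$-algebra and $q\in S[z]$ a monic polynomial of degree $k$. Put $r=zq$. Let $O_q$ be the $r$-adic completion of $S[z]$, and let $K_q=O_q[1/r]$.

Let $I_q\subset G(O_q)$ be the subgroup defined by the Iwahori condition at $z=0$. Let $U_q\subset N(K_q)$ be the $O_q$-span of $U\cap N[z^{\pm1}]$. The sheaf quotients $G(K_q)/I_q$ form a Beilinson–Drinfeld flag space, which is ind-projective over the space $\mathbb A^k$ of polynomials $q$.

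Consider pairs $(q,\sigma)$, with $\sigma\in N(K_q)$, satisfying
$$z^bf(\sigma)\in qO_q^\times,\qquad\gamma(\sigma)\in G(O_q),\qquad\gamma(\sigma)|_{z=0}=1.\tag{4}$$
Consider also triples $(q,\sigma,gI_q)$ satisfying (4) and $g^{-1}\sigma\in U_q$. For these triples we have the invertible change of variables
$$u=g^{-1}\sigma,\quad h=\gamma(\sigma);\qquad g=h\gamma(u)^{-1},\quad\sigma=gu.\tag{5}$$
In the new variables, the conditions become
$$u\in U_q,\qquad z^bf(u)\in qO_q^\times,\qquad h\in G(O_q),\qquad h|_{z=0}=1.\tag{6}$$

Since $f(u)^{-1}\in r^{-1}O_q$, formula (5) bounds the poles of $g^{\pm1}$ and $\sigma$ by $r^a$, for some $a$ independent of $k$. Impose the bound $\sigma\in r^{-a}N(O_q)$ on the pairs too. For large $l$, all conditions then depend only on $\sigma$ modulo $r^lN(O_q)$.

Let $B=B_k$ and $Z_U=Z_{U,k}$ be the spaces of pairs and triples, with $\sigma$ truncated in this way. The conditions in (4) are locally closed, so $B$ is locally closed in a vector bundle over $\mathbb A^k$. The condition $g^{-1}\sigma\in U_q$ is closed, and $g$ is bounded. Hence
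$$\pi_U:Z_U\to B$$
is a projective morphism of schemes of finite type.

Restricting $u$ to the formal disc at zero gives a morphism $\rho_U$ from $Z_U$ to any prescribed jet stack of $\mathfrak X_U$, provided $l$ is large enough. For a given $k$, we choose the jet level and then $l$ large enough for all constructions below in all degrees at most $k$. We keep the notation $\mathfrak X_U$ for the jet stack.

**Lemma 4.1.** *The morphism $\rho_U$ is smooth. In particular, $Z_U$ is smooth.*

*Proof.* We use the lifting criterion for a surjection $S'\to S$ of Artinian local $\mathbb C$-algebras with residue field $\mathbb C$. In this situation
$$O_q=\prod_xS[[z-x]],$$
where $x$ runs over the roots of the reduction of $r$. An $S$-point of $Z_U$ is represented by data $(q,u,h)$ as in (6).

Lift $u$ arbitrarily to $S'$, with any prescribed lift of its jet at zero. Lift $h$, preserving $h|_{z=0}=1$. Weierstrass preparation at each $x$ gives a unique lift of $q$ satisfying (6). Formula (5) gives the required $S'$-point. ∎

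Let $i:B^0\hookrightarrow B$ be the closed locus $q=z^k$, and let $Z_U^0$ be its preimage. On $Z_U$, the function $\nu(u)$ equals the order of $q$ at zero. Thus $\nu\le k$, with equality exactly on $Z_U^0$.

**Lemma 4.2.** *The map $Z_U^0\to\mathfrak X_U^{\nu=k}$ is smooth and surjective, with contractible fibers. After any base change, it induces an isomorphism on Borel–Moore homology by pullback.*

*Proof.* We use reduced structures. Smoothness follows from Lemma 4.1 by base change.

By (5), the pairs $(\sigma,g)$ over a jet $\bar u$, before truncation, form the space
$$(\bar u+z^MU)\times\ker(G(O)\to G).$$
This space is nonempty and contractible in the product topology. The fiber in question is its quotient by translations of $\sigma$ and by right multiplication of $g$ by a congruence subgroup. The quotient map is a tower of affine space bundles, so it has a continuous section. The fiber is therefore a retract of a contractible space.

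For a smooth map $\rho$ with contractible fibers, $\rho_!\rho^!\to\mathrm{id}$ is an isomorphism on stalks. This proves the last assertion. ∎

### 4.2. The action of $A$

Put
$$\mathcal L_U=\pi_{U*}\mathbb C[\dim Z_U],\qquad\mathcal L=\mathcal L_k=\bigoplus_{U\in\mathcal U}\mathcal L_U.$$
Dimensions are taken separately on each connected component. By the decomposition theorem [BBD], $\mathcal L$ is a sum of shifted simple perverse sheaves. By [CG, §8.6],
$$\operatorname{Ext}^j(\mathcal L_V,\mathcal L_U)=H^{BM}_{\dim Z_U+\dim Z_V-j}(Z_U\times_BZ_V),\tag{7}$$
and composition corresponds to convolution.

Let $\mathcal H_{UV}$ parametrize pairs in $Z_U\times_BZ_V$ whose flags agree away from $z=0$. Beauville–Laszlo gluing identifies such a pair with a point of $Z_U$ together with a modification at zero. Thus
$$\mathcal H_{UV}=Z_U\times_{\mathfrak X_U}\mathfrak R_{UV}=\mathfrak R_{UV}\times_{\mathfrak X_V}Z_V.\tag{8}$$
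Only finitely many Schubert cells occur here. Indeed, the identity $g=\gamma(u)\gamma(g^{-1}u)^{-1}$ bounds the modifications on the locus $\nu\le k$.

Smooth pullback to $\mathcal H_{UV}$, followed by proper pushforward to $Z_U\times_BZ_V$, defines
$$\Theta:A\to\operatorname{Ext}^*(\mathcal L,\mathcal L).$$
By (8), $\mathcal H_{UV}\times_{Z_V}\mathcal H_{VW}$ is the pullback of $\mathfrak R_{UV}\times_{\mathfrak X_V}\mathfrak R_{VW}$. Smooth pullback commutes with refined intersection and proper pushforward. Hence $\Theta$ is an algebra homomorphism.

It also preserves degrees. Computing from either side of (8), the part of $\mathcal H_{UV}$ in relative position $w$ has dimension
$$\dim Z_U+\ell(w)-\dim\frac U{U\cap wV}=\dim Z_V+\ell(w)-\dim\frac{wV}{U\cap wV}.$$
Adding the two expressions shows that the gradings (2) and (7) agree.

### 4.3. The locus $B^0$

Define graded $A$-bimodules
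$$J_k=\bigoplus_{U,V}H_*^{BM}(\mathfrak R_{UV}^{\nu\ge k}).$$
They are graded so that the pushforward maps $J_{k+1}\to J_k\to J_0=A$ preserve degrees.

Use Saito's theory [Sa] to fix a decomposition $\mathcal L=\bigoplus_j{}^pH^j(\mathcal L)[-j]$ of complexes of Hodge modules, separately for each component of each $Z_U$. Let $P^j$ be the largest summand of ${}^pH^j(\mathcal L)$ supported on $B^0$. A morphism of perverse sheaves $P^j\to P^{j'}$ then defines an element of $\operatorname{Ext}^{j'-j}(\mathcal L,i_*i^!\mathcal L)$.

**Lemma 4.3.** *There is a graded bimodule map*
$$\Theta^0:J_k\to\operatorname{Ext}^*(\mathcal L,i_*i^!\mathcal L)$$
*compatible with $\Theta$, with the following properties.*

1. *Its kernel is the image of $J_{k+1}$.*
2. *Its image contains the elements defined by all morphisms $P^j\to P^{j'}$.*

*Proof.* The target is the Borel–Moore homology of $\bigsqcup Z_U^0\times_{B^0}Z_V^0$. Over $B^0$, every modification takes place at zero. Lemma 4.2 therefore identifies this homology with $\bigoplus H_*^{BM}(\mathfrak R_{UV}^{\nu=k})$.

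Define $\Theta^0$ as restriction to the open subset $\{\nu=k\}$ of $\{\nu\ge k\}$. This is the construction of $\Theta$ with supports, so it is a bimodule map compatible with $\Theta$. The localization sequence gives (1).

For (2), work with components of dimensions $d$ and $d'$. The space $\operatorname{Hom}(P^j,P^{j'})$ is a pure Hodge structure of weight $d'+j'-d-j$. It maps by a morphism of mixed Hodge structures to
$$H_m^{BM}(Z_U^0\times_{B^0}Z_V^0)(-d'),\qquad m=d+d'-(j'-j).$$
After removing the Tate twist, the classes in question therefore lie in the lowest weight part $W_{-m}H_m^{BM}$.

A lowest weight class on an open subset $Y^\circ$ of a variety $Y$ always extends to $Y$. Indeed, the obstruction lies in $H_{m-1}^{BM}(Y\setminus Y^\circ)$, whose weights are at least $-m+1$. The isomorphism of Lemma 4.2 respects lowest weight parts. Apply this to $\{\nu=k\}\subset\{\nu\ge k\}$, using a sufficiently large union of Schubert cells and a finite approximation to the Borel construction. This proves (2). ∎

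**Lemma 4.4.** *In any fixed degree, $J_k$ vanishes for all sufficiently large $k$.*

*Proof.* Filter by Schubert cells. The cell $w$ contributes only in degrees at least
$$d_{UV}(w)+2\operatorname{codim}_{U\cap wV}\{\nu\ge k\}.$$
Only finitely many $w$ have $d_{UV}(w)$ below a given bound. It suffices to show that, for each of them, the codimension tends to infinity.

This is clear if $f$ is constant. Otherwise choose coordinates on the lattice in which $f$ is a nonzero scalar times a monic polynomial in the first coordinate. Fix the other coordinates. The condition $\nu\ge k$ forces the first coordinate to agree with one of finitely many roots, to order at least $k/\deg f$ minus a constant. This proves the claim. ∎

### 4.4. The moving points

Repeat §4.1 with $r=q$, $b=0$, the lattice $N(O)$, and $G(O_q)$ in place of $I_q$. Omit the condition at $z=0$. We obtain a projective morphism
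$$\pi':Z_k'\to B_k'.$$
Its source is smooth, by the proof of Lemma 4.1.

**Lemma 4.5.** *The map $\pi'$ is semismall on every component. Hence $\mathcal L_k'=\pi'_*\mathbb C[\dim Z_k']$ is perverse.*

*Proof.* Two points in one fiber differ by modifications at distinct points $x_1,\dots,x_m$. Let the relative positions there be the nonzero dominant cocharacters $\xi_1,\dots,\xi_m$. Only finitely many tuples $(\xi_j)$ occur.

First fix the points $x_j$. Form the model $Z''$ using $r=q\prod_j(z-x_j)$. By (5), the elements $g$ and $\sigma$ have poles only along $q$, so restriction defines a map $Z''\to Z'_k$. It is surjective: at an $x_j$ which is not a root of $q$, choose $u\in N_f(O)$ and $h=1$. The lifting argument of Lemma 4.1 shows that this map is smooth. It also shows that the map from $Z''$ to the product of the jet stacks at the $x_j$ is smooth.

Over $[N(O)/G(O)]$, the stack of modifications of type $\xi$ which keep the section regular has relative dimension
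$$\dim\mathrm{Gr}^\xi-\dim\frac{N(O)}{N(O)\cap z^\xi N(O)}=\sum_{\alpha>0}|\alpha(\xi)|-\sum_\varphi\max(0,\varphi(\xi))=-D(\xi).$$
The last equality uses $\det N=1$. In particular, $D(\xi)$ is an integer, so (H1) gives $D(\xi)\ge1$.

Let $Y$ be a component of $Z_k'$. By the two smoothness statements, the pairs in $Y\times_{B_k'}Y$ with prescribed $x_j$ and $\xi_j$ have dimension at most $\dim Y-\sum_jD(\xi_j)$. Allowing the $x_j$ to vary gives the bound
$$\dim Y+\sum_j\big(1-D(\xi_j)\big)\le\dim Y.$$
This is semismallness. ∎

## 5. Proof of Theorem A

For a simple perverse sheaf $\mathcal S$ on $B_k$, put
$$M_{\mathcal S}=\bigoplus_j\operatorname{Hom}(\mathcal S,{}^pH^j\mathcal L_k).$$
Through $\Theta$, this is a finite dimensional graded $A$-module. It is balanced by the relative hard Lefschetz theorem.

**Proposition 5.1.** *Each $M_{\mathcal S}$ is a direct sum of balanced simple modules.*

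*Proof.* We argue by induction on $k$.

Suppose $\mathcal S$ is supported on $B^0$. Lemma 4.3(2) shows that $A\to\operatorname{End}_{\mathbb C}(M_{\mathcal S})$ is surjective. Thus $M_{\mathcal S}$ is zero or a balanced simple module. This includes the case $k=0$.

Otherwise, choose a point in the support with $q=z^{k_0}q_1$, where $q_1(0)\ne0$ and $k_0<k$. Put $k_1=k-k_0$. Let
$$\Omega\subset B_{k_0}\times B'_{k_1}$$
be the open set where $zq_0$ and $q_1$ are coprime.

The Chinese remainder theorem gives an étale map $\phi:\Omega\to B_k$. It is the base change of multiplication of coprime polynomials, and its image contains our chosen point. Under $\phi$, the space $Z_{U,k}$ pulls back to $Z_{U,k_0}\times Z'_{k_1}$. Modifications at zero affect only the first factor. Consequently
$$\phi^*\mathcal L_k=(\mathcal L_{k_0}\boxtimes\mathcal L'_{k_1})|_\Omega,$$
with $A$ acting on the first factor.

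Choose a simple summand $\mathcal E$ of $\phi^*\mathcal S$. The multiplicity module of $\mathcal E$ in $\phi^*\mathcal L_k$ contains $M_{\mathcal S}$ as a direct summand. Since $\mathcal L'_{k_1}$ is perverse, this multiplicity module equals
$$\bigoplus_{\mathcal S_0}M_{\mathcal S_0}\otimes\operatorname{Hom}\big(\mathcal E,(\mathcal S_0\boxtimes\mathcal L'_{k_1})|_\Omega\big).$$
Here $\mathcal S_0$ runs over simple perverse sheaves on $B_{k_0}$, and the Hom spaces lie in degree zero. The induction hypothesis finishes the proof. ∎

Now let $e\in A_0$ be a primitive idempotent. Write $e\mathcal L$ for the summand cut out by $\Theta(e)$.

**The simple module associated with $e$ has a balanced shift.** If not, Proposition 5.1 gives $e\mathcal L_k=0$ for every $k$. By Lemma 4.3(1), every map $eJ_{k+1}\to eJ_k$ is then surjective. So $e$ lifts to every $J_k$ in degree zero. Lemma 4.4 gives $e=0$, a contradiction.

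Let $n(e)$ be the degree in which $e$ acts nontrivially on this balanced simple module. By Proposition 5.1, every $eM_{\mathcal S}$ is concentrated in degree $n(e)$. Hence
$$\mathcal P_e=e\mathcal L_k[n(e)]$$
is a semisimple perverse sheaf for every $k$.

Let $a\in e'Ae$ be homogeneous, where $e'$ is another primitive idempotent. Its degree as a morphism between the normalized projectives is
$$j=\deg a+n(e)-n(e').$$
Suppose that either $j<0$, or $j=0$ and $a$ belongs to the graded radical. We show that $a=0$.

Assume inductively that $a$ lifts to $a_k\in e'J_ke$. Then
$$\Theta^0(a_k)\in\operatorname{Hom}(i^*\mathcal P_e,\,i^!\mathcal P_{e'}[j]).$$
The functor $i^*$ is right perverse exact, and $i^!$ is left perverse exact. So this group vanishes for $j<0$.

For $j=0$, it equals $\operatorname{Hom}({}^pH^0i^*\mathcal P_e,{}^pH^0i^!\mathcal P_{e'})$. The first argument is a quotient of $\mathcal P_e$, and the second is a subobject of $\mathcal P_{e'}$. Hence the group embeds in $\operatorname{Hom}(\mathcal P_e,\mathcal P_{e'})$, and $\Theta^0(a_k)$ maps to $\Theta(a)$. Since $a$ lies in the radical, it kills all the semisimple modules $M_{\mathcal S}$. Thus $\Theta(a)=0$.

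In both cases $\Theta^0(a_k)=0$, so $a$ lifts to $e'J_{k+1}e$. By induction and Lemma 4.4, $a=0$.

The endomorphism algebra of the normalized projectives therefore vanishes in negative degrees and has no radical in degree zero. This proves Theorem A. ∎

## 6. Proof of Theorem B

We apply Kaledin's argument [BM, §5.5].

Webster obtains $\mathcal T$ by sheafifying a sum of spaces $A_{UV}$ over the homogeneous coordinate ring of $X$. That ring is itself a sum of such spaces. Thus (2) defines a $\mathbb G_m$-action on $X$ and an equivariant structure on $\mathcal T$, and the identification $\operatorname{End}(\mathcal T)=A_{\mathcal U}$ is graded.

The Poisson bracket has degree $-2$ [BFN]. Hence the canonical bundle is trivialized by a section of weight $d=\dim X$.

By Theorem A, $\operatorname{End}(\mathcal T)$ is graded Morita equivalent to an algebra $E$ with $E_{<0}=0$ and $E_0$ semisimple. Let $S,S'$ be simple $E_0$-modules. Write $\operatorname{Ext}^i(S,S')_j$ for the part corresponding to generators of degree $j$ in the minimal resolution of $S$. Positivity shows that it vanishes unless $j\ge i$.

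Under the tilting equivalence, $S$ and $S'$ correspond to complexes supported on the projective central fiber. Equivariant Serre duality gives
$$\operatorname{Ext}^i(S,S')_j^*\cong\operatorname{Ext}^{d-i}(S',S)_{d-j}.$$
Nonvanishing therefore also requires $d-j\ge d-i$. Thus $j=i$, and $E$ is Koszul. ∎

**Checking (H1) in the examples.** Consider a quiver with Cartan matrix $C$, dimension vector $\mathbf v$ and framing $\mathbf w$. The function $D$ is linear on each cone obtained by ordering all the coordinates together with zero. The rays of these cones are generated, up to sign, by vectors with entries $0$ and $1$. If such a vector has $\mathbf u_i$ nonzero entries at vertex $i$, then
$$2D=\mathbf u\cdot(\mathbf w-C\mathbf v)+\mathbf u\cdot C\mathbf u.$$
Suppose $\mathbf w-C\mathbf v\ge0$. In finite type, this expression is positive for $\mathbf u\ne0$. In affine type, including the Jordan quiver, it is positive provided $\mathbf w\ne0$: on multiples of the null root it equals $\mathbf u\cdot\mathbf w$. These theories include all the examples listed after Theorem B; see [W2, W3, NT].

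## 7. Proof of Theorem C

### 7.1. An integral form

Take $G=GL_n$ and $N=\mathfrak{gl}_n\oplus\mathbb C^n$. The BFN resolution is $\operatorname{Hilb}^n(\mathbb C^2)$.

A point $\eta$ off the walls of §1.3 determines an Iwahori subgroup. It also determines a stable lattice, spanned by the vectors $z^ke_i$ with $\eta_i+k>0$ and the matrices $z^kE_{ij}$ with $\eta_i-\eta_j-s+k>0$. These pairs are conjugate to pairs with our fixed Iwahori subgroup.

We recall Webster's description of the resulting category [W1, §3], [W2, §2]. Let $\Lambda$ be $\mathbb Z$ or a field. Let $\widehat W$ act on $\Lambda[t_1,\dots,t_n]$ through $S_n$. Define $\mathcal A_\Lambda(s)$ to have the chambers as objects. Its morphisms are generated inside $\operatorname{Frac}(\Lambda[t])\rtimes\widehat W$ by the following elements.

- Polynomials, as endomorphisms of each object, with $\deg t_i=2$.
- Elements $w:\eta\to w\eta$, of degree zero.
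- Crossings of a matter wall $\varphi=0$, of degree one. Here $\varphi=\eta_i-k$ or $\eta_i-\eta_j-s-k$. The operator is the linear part $\dot\varphi(t)$ if $\varphi$ changes from positive to negative, and is $1$ otherwise.
- Crossings of a root wall $\alpha=0$, of degree $-2$. The operator is $\dot\alpha(t)^{-1}(1-s_\alpha)$.

For $\Lambda=\mathbb C$, this is the convolution category on the lattices above. For generic $s$, it gives the endomorphism algebra of Webster's tilting generator.

For $w\in\widehat W$, choose a generic straight path from the chamber of $\eta$ to that of $w^{-1}\eta'$. Let $b_w$ be the product of its crossings, followed by $w$. It has degree $d(\eta,w^{-1}\eta')$. For any choice of paths,
$$\operatorname{Hom}(\eta,\eta')=\bigoplus_{w\in\widehat W}b_w\,\Lambda[t].\tag{9}$$

Here is a proof valid over $\Lambda$. Order terms by the number of root walls crossed. The leading term of $b_w$ is $\pm w\prod\dot\varphi/\prod\dot\alpha$, which proves independence.

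For spanning, temporarily replace the matter factors $t_i-t_j$ by $t_i-t_j-\beta$, with $\beta$ a new variable. By the basis theorem for the affine nil-Hecke algebra, a leading coefficient of any morphism has denominator dividing $\prod\dot\alpha$. After inverting the roots, that coefficient is divisible by $\prod\dot\varphi$, because this property holds for generators and is preserved by composition. The matter factors are now coprime to the roots. We can therefore subtract a polynomial multiple of $b_w$ and induct. Finally, set $\beta=0$.

Let $\mathcal A^0_\Lambda(s)$ be the subcategory spanned by the terms with $|w|=0$.

**Lemma 7.1.** *These categories and the functions $\delta_{\lambda,m}$ depend only on the Farey interval. There is $p_0(n)$ such that for $p>p_0(n)$ and every Farey interval, both $\mathcal A_{\mathbb F}$ and $\mathcal A^0_{\mathbb F}$ are positive, and $\mathcal A_{\mathbb F}$ is graded Morita equivalent to a Koszul algebra.*

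*Proof.* A chamber is specified by strict bounds on the coordinates and their differences. Such a system is solvable exactly when the sum of the bounds around every simple cycle is positive. These sums have the form $k+js$, with $k\in\mathbb Z$ and $|j|\le n$.

Thus the possible sign vectors are constant on a Farey interval. So are the sign vector of $\eta_\lambda$ and the sign conditions defining $C_\lambda$. This proves the first assertion.

Over $\mathbb C$, positivity follows from Theorem A and the proof of Lemma 3.2. Koszulity follows from Theorem B. Both statements descend to $\overline{\mathbb Q}$.

There are finitely many chambers modulo $\widehat W$. Their decompositions into normalized indecomposable objects are given by finitely many morphisms. These are defined over a localization $R$ of a ring of algebraic integers at one element. By (9), all graded pieces of the resulting Hom spaces are finite projective $R$-modules. Their ranks do not change under reduction, so positivity persists.

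The algebra on a set of chamber representatives is finitely generated over $R$. In characteristic zero it is finite over a finitely generated center, since it is the endomorphism algebra of a tilting bundle. After localizing $R$, the same holds over $R$. The finite linear resolutions of the graded simple modules can then be defined over $R$. By generic freeness, they remain exact under reduction outside finitely many primes.

There are finitely many Farey intervals, so one bound works for all of them. ∎

### 7.2. Comparison with $H_c$

Assume from now on that $p>p_0(n)\ge2n$, $0<c<p$ and $s=c/p$. The following comparison is an instance of Webster's method [W2, W4]. We include the calculation to fix conventions and to cover every $c$.

The Dunkl–Opdam elements $u_i=x_iy_i-c\sum_{j<i}(ij)$ commute. The algebra $H_c$ is generated by them, the simple reflections $s_i$, and
$$\tau=x_1(12\cdots n),\qquad\tau'=(12\cdots n)^{-1}y_1.$$
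See [GSV, §3]. Let $\sigma_i\in\widehat W$ be the simple transpositions, and put $\varpi(a)=(a_n+1,a_1,\dots,a_{n-1})$. The usual embedding into the trigonometric Cherednik algebra gives an embedding $H_c\subset\mathbb F(u)\rtimes\widehat W$ with
$$s_i\mapsto\sigma_i+\frac c{u_i-u_{i+1}}(1-\sigma_i),\qquad\tau\mapsto\varpi,\qquad\tau'\mapsto\varpi^{-1}u_1.\tag{10}$$

Call an $H_c$-module *integral* if it is a sum of generalized $u$-weight spaces with weights in $\mathbb F_p^n$. For $a\in\mathbb Z^n$, put
$$\eta(a)_i=\frac1p\Big(a_i+\frac{i-1/2}n\Big).$$

**Proposition 7.2.** *Integral $H_c$-modules are equivalent to $\mathcal A_{\mathbb F}(s)$-modules on which the $t_i$ act locally nilpotently. The weight space of $a$ becomes the value at $\eta(a)$.*

*Likewise, $\mathcal A^0_{\mathbb F}(s)$-modules with this nilpotence property correspond to $\mathbb Z$-graded integral modules on which $\sum u_i$ has generalized eigenvalue $j$ in degree $j$. The value at $\eta(a)$ lies in degree $\sum a_i$.*

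*Proof.* Complete $H_c$ at the augmentation ideal of the central subalgebra $\mathbb F[u_1^p-u_1,\dots,u_n^p-u_n]^{S_n}$. This gives an idempotent for each weight in $\mathbb F_p^n$. At the weight $a$, use the coordinates $t=u-a$.

A group element $w$ in (10) can carry weight $a$ to weight $a'$ only if $wa\equiv a'\pmod p$. Replace it by its linear part followed by translation by $(a'-wa)/p$. This is a bijection from the set of such $w$ to $\widehat W$. It respects composition and the action on $t$.

Consider the finer arrangement $p\eta_i\in\mathbb Z$, $p(\eta_i-\eta_j)\in\mathbb Z$, and call its regions *cells*. Up to permutation of coordinates, each cell contains exactly one point $\eta(a)$. The generators in (10) correspond to crossing the $n+1$ facets of this cell, as follows.

- The generator $\tau$ moves the last coordinate to the right across $(a_n+1)/p$, with factor $1$.
- The generator $\tau'$ moves the first coordinate to the left across $a_1/p$, with factor $t_1+a_1$. This is $t_1$ if a matter wall is crossed, and is a unit otherwise.
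- Suppose $a_i\not\equiv a_{i+1}$. The component of $s_i$ preserving the weight is a power series. The other component is
$$\sigma_i\,\frac{u_i-u_{i+1}+c}{u_i-u_{i+1}}.$$
Its factor is a unit unless $a_{i+1}\equiv a_i+c$. In that case it is a unit times $t_{i+1}-t_i$, as prescribed for the matter crossing.
- Suppose $a_i\equiv a_{i+1}$. Then
$$s_i-1=(c-t_i+t_{i+1})\,\frac1{t_i-t_{i+1}}(1-\sigma_i).$$
Since $c\ne0$, this is a unit times the root crossing.

Every generic straight path is a sequence of these moves. By (9), the completed weight category of $H_c$ is therefore the completion of the full subcategory on the $\eta(a)$. Every chamber contains a cell, so this subcategory is equivalent to all of $\mathcal A_{\mathbb F}(s)$.

Finally, $w$ has Euler degree $|w|$ in (10). The condition $|w|=\sum a_i'-\sum a_i$ says exactly that its replacement has translation sum zero. This proves the graded statement. ∎

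### 7.3. Graded Verma modules

Let $\Delta(\lambda,m)$ and $L(\lambda,m)$ denote the Verma module and its simple head, with lowest degree
$$E(\lambda,m)=pm-c\,\kappa(\lambda).$$
We regard them as $\mathcal A^0_{\mathbb F}$-modules. We call the additional grading coming from this category the $v$-grading.

**Proposition 7.3.** *The module $\Delta(\lambda,m)$ has a $v$-grading with character $\delta_{\lambda,m}$. Its head is balanced.*

*Proof.* By translation, assume $m=0$. On the lowest degree space, the $u_i$ act as $-c$ times the Jucys–Murphy elements. The weights are $-c$ times the content sequences of standard tableaux. They are distinct modulo $p$, and they determine the shape. The row-reading tableau gives the chamber of $\eta_\lambda$.

Thus $\Delta(\lambda,0)$ is the universal module generated by a vector $\omega$ at $\eta_\lambda$ which is killed by all $t_i$ and by all morphisms to cells of smaller Euler degree. These relations are $v$-homogeneous. Give $\omega$ degree zero.

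By (9), the vectors $b_w\omega$ span the module. Each corresponds to a straight path starting near $\eta_\lambda$. We claim that, for a suitable choice of paths, the vector vanishes whenever the endpoint lies outside $C_\lambda$.

Choose the starting point in the chamber of $\eta_\lambda$, sufficiently close to the vertex $\theta=0$ of $C_\lambda$. The path then first leaves $C_\lambda$ while all $|\theta_i|<1/p$. There are two possibilities.

- It crosses $\theta_1=0$. It then enters a cell of smaller Euler degree, where the module vanishes.
- It crosses $\theta_i=\theta_j$ for two adjacent boxes. The Euler degree is still minimal. The new content sequence comes from a standard tableau by exchanging two consecutive entries in the same row or column. This is not the content sequence of any standard tableau, since two addable boxes of a partition cannot have contents differing by one. Again the module vanishes there.

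The paths ending in $C_\lambda$ therefore span. We count them in Euler degree $E(\lambda,0)+j$, where they correspond to the cells of that degree in $C_\lambda$. For the distinguished point of such a cell, the numbers $p\theta_i$ form a set
$$\Big\{m_i+\frac{i-1/2}n\Big\}_{i=1}^n,\qquad m_i\ge0,\quad\sum m_i=j.$$
The remaining datum is a standard tableau, which records their order in the boxes. The count is
$$\binom{j+n-1}{n-1}\dim S^\lambda.$$
This is the dimension of the degree $j$ part of $\mathbb F[x]\otimes S^\lambda$. Our spanning vectors are thus a basis, and their degrees give $\delta_{\lambda,0}$.

The head has a one dimensional space at $\eta_\lambda$, in degree zero. By Lemma 7.1 some shift of the head is balanced. That shift must be zero. ∎

### 7.4. Conclusion

The module $\Delta(\lambda,0)$ is generated by a one dimensional weight space. It is therefore a quotient of the projective cover of its balanced head. By Lemma 7.1,
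$$\delta_{\lambda,0}=\operatorname{ch}_vL(\lambda,0)+\sum_{E(\mu,m)>E(\lambda,0)}d^m_{\lambda\mu}(v)\operatorname{ch}_vL(\mu,m),\qquad d^m_{\lambda\mu}\in v\mathbb N[v].$$
Here $\operatorname{ch}_v$ is the $v$-graded dimension, as a function of the chamber. There are finitely many labels in each bounded range of $E$, so this unitriangular system can be inverted. The result expresses the balanced function $\operatorname{ch}_vL(\lambda,0)$ in the form (1), with $Q^m_{\lambda\mu}\in v\mathbb Z[v]$.

For uniqueness, let $\eta_{\mu,m}$ be a translate of $\eta_\mu$ by an integer vector of sum $m$. The description of the lowest weights shows that $\delta_{\mu,m}(\eta_{\mu,m})=1$. It also shows that every other $\delta_{\mu',m'}$ with $E(\mu',m')\ge E(\mu,m)$ vanishes there.

Take the difference of two solutions, and evaluate at a label of minimal $E$ with nonzero coefficient. That coefficient lies in $v\mathbb Z[v]$ and is invariant under $v\mapsto v^{-1}$, which is impossible. Together with Lemma 7.1, this proves part (1).

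The same argument gives the recursion. Process the labels in order of increasing $E$. At $(\mu,m)$, evaluate the sum already constructed at $\eta_{\mu,m}$, obtaining $\sum_ja_jv^j$. Then
$$Q^m_{\lambda\mu}=\sum_{j>0}(a_{-j}-a_j)v^j.$$

Setting $v=1$ in the composition multiplicities gives the formula in part (2). To bound its terms, recall that $\mathbb F[x_1^p,\dots,x_n^p]^{S_n}$ is central [BFG]. Its augmentation ideal kills $L(\lambda)$. Thus $\operatorname{ch}L(\lambda)$ has degree at most $pn(n+1)/2-n$. Multiplication by $\sum_j(-\mathsf q)^j[\bigwedge^j\mathbb F^n]$ sends $\operatorname{ch}\Delta(\mu)$ to $[S^\mu]$. This gives the stated bound on the exponents.

For part (3), we identify the simple objects under Proposition 7.2. Each $L(\lambda)$ is $v$-gradable by Proposition 7.3. Conversely, a $v$-graded simple module is a module over the finite dimensional quotient of $\mathcal A_{\mathbb F}$ by its graded radical. This quotient is also graded by $|w|$, so its simple modules admit that grading. The corresponding $H_c$-module is then simple, finite dimensional and Euler graded. Hence it is some $L(\lambda)$.

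Proposition 7.2 and Lemma 7.1 now give the required equivalence with nilpotent modules over a Koszul algebra. ∎
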